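\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Gram}{Gram}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\BR}{\underline{R}}
\newcommand{\Sym}{\mathrm{Sym}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Solving one linear system is as hard as matrix multiplication:\\
Lower bounds for randomized numerical linear algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Sparse subspace embeddings solve approximate least squares regression for a
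matrix $A$ of rank $r$ in time $\tilde O(\nnz(A)+r^\omega)$, where $\omega$ is
the exponent of matrix multiplication [Nelson--Nguyen, FOCS 2013]. We prove a
matching lower bound of $\Omega(\nnz(A)+r^\omega)$ in the same real-number model
of computation. It uses no hardness assumption, and it holds for randomized
algorithms and for every finite approximation factor.

Our main result is that solving a single $n\times n$ system $Ax=b$ takes
$\Omega(n^\omega)$ arithmetic operations. This holds even if additions and
comparisons are free, roots can be extracted at unit cost, $A$ is positive
definite, and the algorithm need only succeed with positive probability. Thus
the exponent of linear system solving is $\omega$.

We also show that exact $n\times d$ regression is as hard as a
$d\times n\times d$ matrix product, and that rank-$k$ approximation of a sparse
$n\times n$ matrix, to within any factor, is as hard as an $n\times k\times k$
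product. The hardness of a product is measured here by its border rank. For
algorithms using field operations and comparisons, we obtain $\Omega(n^\omega)$
bounds for estimating one leverage score or the least eigenvalue to within any
factor, for testing positive definiteness, and for reducing the residual of a
linear system by one percent.
\end{abstract}

\section{Introduction}\label{sec:intro}

The fastest known algorithms for many approximate problems in numerical linear
algebra have two phases. They first compress the input with a random subspace
embedding, and then solve a small dense problem using fast matrix
multiplication. This approach is due to Sarl\'os \cite{Sarlos06}. Clarkson and
Woodruff \cite{CW13} showed that the first phase can run in time proportional to
$\nnz(A)$, the number of non-zero entries of the input. Nelson and Nguyen
\cite{NN13} then reached time $\tilde O(\nnz(A)+r^\omega)$ for approximate
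regression and leverage scores, where $r=\rank(A)$, and time
$\tilde O(\nnz(A)+nk^{\omega-1})$ for rank-$k$ approximation.\footnote{As is
customary, upper bounds quoted with exponent $\omega$ hide an $o(1)$ in the
exponent. Our lower bounds do not.} Later work removed logarithmic factors
\cite{CSWZ23,CDDR24}, and Heidary \cite{Heidary26} recently proved that the
SparseStack embedding has the dimension and sparsity conjectured in \cite{NN13}.

The running time $\nnz(A)+r^\omega$ is often described as optimal. Its first
term is the cost of reading the input. Its second term is the cost of the known
methods for solving one $r\times r$ linear system, and whether that cost is
necessary is an old question (see \cite[Chapter 16]{BCS97}). Inversion and the
determinant are known to be as hard as matrix multiplication \cite{BS83,BCS97},
and so is computing a basis for a kernel \cite{BKL91}. These results do not
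extend to a single system, whose output is only a vector. The evidence for its
hardness has been of other kinds, such as lower bounds on the number of
matrix--vector queries \cite{BHSW20} and reductions from conjecturally hard rank
problems \cite{BV21}. For leverage scores, reductions from triangle detection
are known when high accuracy is required \cite{MNSUW18}.

We settle the question in the model of \cite{NN13}, where time is the number of
operations on real numbers. We give the algorithm somewhat more power than that.

\begin{definition}\label{def:model}
A \emph{program} computes a sequence of \emph{values}, starting from its real
inputs and the constant $1$. Real linear combinations of earlier values are
free. A \emph{counted step} forms a product $uv$, a quotient $u/v$, or a root
$u^{1/j}$ (with $u\ge0$ and $j$ a positive integer) of earlier values. We call
$u,v$ its \emph{operands}, and we call the $v$ of a quotient a \emph{divisor}.

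An \emph{algorithm} is a finite tree whose nodes are such steps or free
three-way tests of the sign of a value, and whose leaves list the outputs. An
illegal division or root is caught by a test and leads to a leaf reporting
failure. The \emph{cost} is the largest number of counted steps on a path. The
algorithm is \emph{rational} if it extracts no roots. A \emph{randomized
algorithm} of cost $T$ is a probability distribution over algorithms of cost at
most $T$, with success a measurable event in the tree and the input.
\end{definition}

The tree and its real constants may depend arbitrarily on the dimensions of the
problem. A real RAM algorithm running in time $T$ unrolls into a tree of cost at
most $T$.

We write $\langle a,b,c\rangle$ for the trilinear form $\tr(XYZ)$, where $X$ is
$a\times b$, $Y$ is $b\times c$ and $Z$ is $c\times a$. We write $\BR(a,b,c)$
for its border rank over $\C$. This is a standard measure of the complexity of
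multiplying an $a\times b$ matrix by a $b\times c$ matrix, and
$n^\omega\le\BR(n,n,n)\le n^{\omega+o(1)}$ \cite[Chapter 15]{BCS97}. The
function $\BR$ is symmetric, and it is monotone and subadditive in each
argument. Changing the arguments by constant factors therefore changes $\BR$ by
a constant factor.

\paragraph{Our Main Contribution:} We show that any randomized algorithm that
solves $n\times n$ linear systems has cost at least
$(\lfloor n/3\rfloor^\omega-2)/6$ (Theorem~\ref{thm:solve}). It follows that the
regression bound of \cite{NN13} is optimal up to lower order factors, whatever
the value of $\omega$. We also show that the matrix products in the leverage
score and low rank approximation algorithms of \cite{NN13} cannot be avoided.
Finally, we show that no randomized algorithm for \emph{exact} regression has a
better exponent than forming the normal equations. So sketching can improve that
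exponent only because it is allowed to approximate.

These are statements about exact arithmetic on arbitrary real inputs. The hard
instances have zero or very small optimum, or very large condition number. This
is unavoidable, since iterative methods solve well conditioned systems to fixed
accuracy in time $O(n^2)$. We prove nothing about the bit complexity of solving
polynomially conditioned systems to inverse polynomial accuracy.

\subsection{Problem Statements and Bounds}

\begin{figure}[t]
\begin{center}
\begin{small}
\begin{tabular}{|l|l|l|l|}
\hline
problem & known upper bound & lower bound & Theorem\\ \hline
positive definite linear system & $O(n^\omega)$ & $\Omega(n^\omega)$ &
\ref{thm:solve}\\
\quad with bandwidth $w$ & $O(nw^{\omega-1})$ & $\Omega(nw^{\omega-1})$ &
\ref{thm:solve}\\
approximate leverage scores & $\tilde O(\nnz(A)+r^\omega)$ \cite{NN13} &
$\Omega(r^\omega)$ & \ref{thm:leverage}\\
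approximate regression & $\tilde O(\nnz(A)+r^\omega)$ \cite{NN13} &
$\Omega(\nnz(A)+r^\omega)$ & \ref{thm:approx}\\
exact regression & form and invert $A^TA$ & $\Omega(\BR(d,n,d))$ &
\ref{thm:exact}\\
low rank approximation & $\tilde O(\nnz(A)+nk^{\omega-1})$ \cite{NN13} &
$\Omega(\BR(n,k,k))$ & \ref{thm:lowrank}\\ \hline
\end{tabular}
\end{small}
\end{center}
\caption{Upper bounds and our lower bounds. The leverage score bound is for
rational algorithms, and all the others allow roots. The term $nk^{\omega-1}$ is
the cost of an $n\times k\times k$ product done in square
blocks.}\label{fig:bounds}
\end{figure}

Figure~\ref{fig:bounds} lists the results. In the problems below, $K\ge1$ is any
finite number and may depend on the dimensions. The upper bounds for the
approximate problems are for constant $K>1$. We use $\|\cdot\|$ for the
Euclidean norm and $\|\cdot\|_F$ for the Frobenius norm.

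\paragraph{Approximating Leverage Scores:} The $i$th leverage score of $A$ is
the squared norm of the projection of $e_i$ onto the column space of $A$. Given
$A$ and $i$, output this number to within a factor $K$.

\paragraph{Least Squares Regression:} Given $A\in\R^{n\times d}$ and
$b\in\R^n$, output $x$ with $\|Ax-b\|\le K\min_y\|Ay-b\|$. The case $K=1$ is
\emph{exact} regression.

\paragraph{Low Rank Approximation:} Given $A\in\R^{n\times n}$, output
$L\in\R^{n\times k}$ and $R\in\R^{k\times n}$ with
$\|A-LR\|_F\le K\min_{\rank(B)\le k}\|A-B\|_F$.

\subsection{Our Techniques}

The classical way to prove that a function is as hard as matrix multiplication
is to find $\tr(XYZ)$ in its Taylor expansion, because the low order Taylor
coefficients of a cheap function have small tensor rank \cite{Strassen73,BS83}.
This works for the determinant, since the cubic term of $\log\det(I+E)$ is
$\tr(E^3)/3$. It fails for $A^{-1}b$, whose terms of bounded order take only a
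bounded number of matrix--vector products. For the same reason, no program that
calls the solver as a subroutine can prove the bound
(Remark~\ref{rem:blackbox}).

We look inside the solver instead. The function $A^{-1}b$ has a pole along
$\det A=0$. So a suitable product $Q$ of the quantities that the solver divides
by must be a multiple of $\det A$, and the Taylor coefficients of $Q$ have small
rank. We know nothing about the cofactor $Q/\det A$, whose degree may be
exponential.

The closest earlier work deals with exactly this difficulty. Building on Andrews
and Forbes \cite{AF22}, Andrews \cite{Andrews22} proved that every non-zero
polynomial in the ideal of $r\times r$ minors needs $\Omega(\BR(r,r,r))$
multiplications, and used this for polynomial identity testing. The idea of
degenerating such a polynomial to a product of leading principal minors comes
from those papers. For rational algorithms and general square matrices, the
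$\Omega(n^\omega)$ bound follows from Andrews's theorem together with our
Lemma~\ref{lem:denominator}. We have not seen this consequence stated. The rest
of our results need three more ideas.

The first handles roots, which the Cholesky and QR factorizations both use. Now
$Q$ is an algebraic function, possibly with exponentially many branches, and
multiplying the branches together is too expensive. We degenerate the whole
characteristic polynomial of $Q$, using Borel's fixed point theorem, and follow
a branch of largest size.

The second handles tall matrices. There the pole lies along $\det(A^TA)=0$, and
no single minor can account for the dependence on $n$. We degenerate twice. A
unipotent subgroup of the complex orthogonal group first turns $Q$ into a
function of $A^TA$, and the second degeneration makes that function explicit.

The third handles low rank approximation, where the output is only approximate
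and is determined only up to $(L,R)\mapsto(LG^{-1},GR)$. Neither factor need be
hard by itself. We show that the second derivatives of the two factors add up to
a matrix product.

\section{Analysis}\label{sec:analysis}

A complex trilinear form has \emph{rank} at most $\rho$ if it is a sum of $\rho$
products of three linear forms, one in each argument. It has \emph{border rank}
at most $\rho$ if it is a limit of such forms. Border rank does not increase
under scaling, linear substitutions in the arguments, or limits. For an analytic
function $g$ we write $D^jg(z)$ for its $j$th derivative at $z$, a symmetric
$j$-linear form. Thus $D^3g(z)[x_1,x_2,x_3]$ is the coefficient of
$\alpha\beta\gamma$ in $g(z+\alpha x_1+\beta x_2+\gamma x_3)$.

We write $\C[V]$ and $\C(V)$ for the polynomials and the rational functions on a
complex vector space $V$. The space of complex symmetric $n\times n$ matrices is
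$\Sym_n$. The leading $j\times j$ minor $\Delta_j$ is an irreducible polynomial
on $\Sym_n$. We use the following standard results.

\begin{theorem}[Bini, Sch\"onhage \cite{Bini80,Schonhage81}]\label{thm:tau}
The direct sum of $p$ copies of $\langle h,h,h\rangle$ has border rank at least
$ph^\omega$.
\end{theorem}

\begin{theorem}[Borel {\cite[Theorem 10.4]{Borel91}}]\label{thm:borel}
A connected solvable linear algebraic group acting algebraically on a non-empty
complex projective variety has a fixed point.
\end{theorem}

\begin{fact}[see \cite{BCR98,vdD98}]\label{fact:semi}
(a) A semialgebraic function on $U\subseteq\R^N$ is analytic on an open
semialgebraic subset of full measure in $U$, and there it satisfies a non-zero
polynomial equation. (b) Given a semialgebraic family of functions of one
variable, there is a number $N_0$ such that the domain of each function is a
union of at most $N_0$ points and intervals on which the function is continuous
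and monotone.
\end{fact}

The first lemma is a variant of the arguments of \cite{Strassen73,BS83}. In it
we allow complex inputs, and a root step may return any analytic $g$ with
$g^j=u$.

\begin{lemma}\label{lem:jets}
Suppose that all values of a program of cost $T$ are analytic near a point $z$,
and that each operand is either non-zero at $z$ or identically zero near $z$.
\begin{enumerate}
\item[(a)] There are complex linear forms $\ell_1,\dots,\ell_{3T}$ such that
$D^2g(z)$ lies in the span of the $\ell_t\otimes\ell_t$ for every value $g$.
\item[(b)] If $Q$ is a product of powers of divisors, then $D^3Q(z)$ has border
rank at most $6T+2$.
\end{enumerate}
\end{lemma}
\begin{proof}
A step with an operand that is identically zero returns zero. With suitable
branches of the complex logarithm, every other counted step is
$\exp(\log u\pm\log v)$ or $\exp((\log u)/j)$ near $z$. So all values, and the
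logarithms of all divisors, are obtained from linear combinations and at most
$3T$ steps $u_t\mapsto\phi_t(u_t)$, where each $\phi_t$ is an analytic function
of one variable. One more exponential gives $Q$.

Write $g^{(i)}$ for the homogeneous part of degree $i$ of the Taylor series of
$g$ at $z$, and let $\ell_t=u_t^{(1)}$. If $g=\phi_t(u_t)$, then
\[
g^{(2)}=\phi_t'\,u_t^{(2)}+\tfrac12\phi_t''\,\ell_t^2,\qquad
g^{(3)}=\phi_t'\,u_t^{(3)}+\phi_t''\,\ell_t\,u_t^{(2)}
+\tfrac16\phi_t'''\,\ell_t^3,
\]
with the derivatives of $\phi_t$ taken at $u_t(z)$. By induction, every
quadratic part is a linear combination of the $\ell_t^2$, which proves (a). By
the same induction, every cubic part has the form $\sum_t\ell_t^2m_t$ with the
$m_t$ linear. Since
$\ell^2m=\lim_{s\to0}((\ell+sm)^3-\ell^3)/(3s)$, the cubic part of $Q$ is a
limit of sums of $2(3T+1)$ cubes of linear forms. The trilinear form of a cube
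has rank at most one, which proves (b).
\end{proof}

Recall that an element of an extension field of $\C(V)$ is \emph{integral} if it
satisfies a monic equation with coefficients in $\C[V]$. The integral elements
form a ring that is closed under taking roots. An integral element of $\C(V)$ is
a polynomial, and the characteristic polynomial of an integral element of a
finite extension has its coefficients in $\C[V]$.

\begin{lemma}\label{lem:denominator}
Suppose that the inputs of a program lie in $\C[V]$ and its values lie in an
extension field of $\C(V)$. Then there is a product $Q$ of powers of divisors
such that $Qg$ is integral for every value $g$.
\end{lemma}
\begin{proof}
Start with $Q=1$. Since $1$ is a value, the invariant says in particular that
$Q$ is integral. Linear combinations preserve the invariant. So do roots,
because $(Qu^{1/j})^j=Q^{j-1}(Qu)$. After a product $uv$, replace $Q$ by $Q^2$.
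After a quotient $u/v$, replace $Q$ by $Q\cdot(Qv)$. In both cases the new $Q$
is the old one times an integral element. The new $Q$ times the new value is
$(Qu)(Qv)$ or $Q(Qu)$ respectively, which is integral.
\end{proof}

We keep track of all the branches of $Q$ at once through the following notion.

\begin{definition}
Let $f=Z^m+a_1Z^{m-1}+\dots+a_m$, where the $a_j\in\C[V]$ are not all zero, and
let $H\in\C[V]$ be non-zero. A bounded convex open set $\Omega\subset V$ is
\emph{admissible} if $H$ has no zero on its closure. We call $(f,H)$ a
\emph{split pair} if on every admissible $\Omega$ we have
$f=\prod_{i=1}^m(Z-q_i)$ with the $q_i$ holomorphic on $\Omega$. The $q_i$ are
the \emph{branches} of the pair. We say that $\Delta\in\C[V]$ \emph{divides} the
pair if it divides every $a_j$. We call the pair \emph{$\rho$-cheap} if
$D^3q(z)$ has border rank at most $\rho$ for every branch $q$ and every point
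$z$ of its domain.
\end{definition}

The holomorphic functions on $\Omega$ form an integral domain. Hence every
holomorphic solution of $f(q)=0$ on an admissible set is a branch.

\begin{lemma}\label{lem:pair}
Let $V$ be the complexification of a real space of inputs, and let
$y\in\C(V)$. Suppose a randomized algorithm of cost $T$ outputs $y(z)$ with
positive probability for each $z$ in a non-empty open set of real inputs. Let
$\Delta$ be a product of distinct irreducible factors of the reduced denominator
of $y$. Then there is a $(6T+2)$-cheap split pair on $V$ that $\Delta$ divides.
\end{lemma}
\begin{proof}
By Fubini's theorem, some tree outputs $y$ on a set of positive measure, and so
does one of its paths. Consider the program formed by the steps on this path.
The set of inputs on which it is defined and outputs $y$ is semialgebraic. By
Fact~\ref{fact:semi}(a) this set contains a ball on which every value is
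analytic and algebraic over $\C(V)$. Replace each step that has an identically
zero operand by the constant zero. The complex-valued analytic functions on the
ball form an integral domain, so the values generate a field $\mathbb L$ of some
finite degree $m$ over $\C(V)$.

Take $Q\ne0$ from Lemma~\ref{lem:denominator}, and let
$f=Z^m+\sum_ja_jZ^{m-j}$ be its characteristic polynomial over $\C(V)$. Then
$a_j\in\C[V]$ and $a_m\neq0$. The element $Qy$ is also integral, and its
characteristic polynomial has coefficients $a_jy^j$. These are therefore
polynomials, so $\Delta$ divides every $a_j$.

Let $\theta$ be a primitive element of $\mathbb L$, with monic minimal
polynomial $F$. Write each value, and the inverse of each operand, as a
polynomial in $\theta$ over $\C(V)$. Let $H$ be the product of all denominators
in these expressions and in $F$, multiplied by the numerator of the discriminant
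of $F$. An admissible set is simply connected, so $F$ has $m$ distinct
holomorphic roots on it. Substituting them for $\theta$ gives the $m$ embeddings
of $\mathbb L$ over $\C(V)$ into the meromorphic functions on that set. Hence
$f=\prod_i(Z-q_i)$, where the $q_i$ are the images of $Q$. Under each embedding
the values are holomorphic, the operands vanish nowhere, and the relations of
the program hold. So Lemma~\ref{lem:jets}(b) applies to each $q_i$ at every
point.
\end{proof}

Let a group $G$ act linearly on $V$. A polynomial $a$ is \emph{semi-invariant}
with character $\chi$ if $a\circ g=\chi(g)a$ for all $g\in G$. We call a
function on $\Omega$ a \emph{$G$-limit} of a split pair if it is a locally
uniform limit of functions $c\cdot(q\circ g)$, where $c\in\C$, $g\in G$, and $q$
is a branch on $g\Omega$. Derivatives of holomorphic functions converge along
with the functions. So if the pair is $\rho$-cheap, then the third derivatives
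of its $G$-limits have border rank at most $\rho$.

\begin{lemma}\label{lem:degenerate}
Let $G$ be a connected solvable linear algebraic group acting linearly on $V$.
Let $(f,H)$ be a split pair divisible by a semi-invariant $\Delta$. Then there
is a split pair $(\bar f,\bar H)$, with $\bar f=Z^m+\sum_j\bar a_jZ^{m-j}$, such
that
\begin{enumerate}
\item[(a)] $\Delta$ divides $(\bar f,\bar H)$;
\item[(b)] $\bar H$ is semi-invariant, and the $\bar a_j^{\,m!/j}$ are
semi-invariant with a common character;
\item[(c)] every branch of $(\bar f,\bar H)$ is a $G$-limit of $(f,H)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The tuple $(a_j^{m!/j})_{j\le m}$ and the polynomial $H$ are non-zero vectors in
two finite-dimensional representations of $G$. They define a point in a product
of two projective spaces. By Theorem~\ref{thm:borel}, the Zariski closure of the
orbit of this point contains a fixed point. An orbit is constructible, so its
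Zariski closure equals its Euclidean closure. Hence there are $g_s\in G$ and
non-zero scalars $c_s,c_s'$ such that, as $s\to\infty$,
\[
\bigl((c_s^{\,j}\,a_j\circ g_s)^{m!/j}\bigr)_{j\le m}
\qquad\text{and}\qquad c_s'\,H\circ g_s
\]
converge to non-zero eigenvectors of $G$. Call the second limit $\bar H$. The
polynomials $c_s^{\,j}\,a_j\circ g_s$ have bounded degree and are uniformly
bounded on the unit ball. Along a subsequence they converge to polynomials
$\bar a_j$, not all zero. This gives (b). Each $a_j\circ g_s$ is a multiple of
$\Delta$, and the multiples of $\Delta$ of bounded degree form a closed
subspace. This gives (a).

Let $\Omega$ be admissible for $\bar H$. For large $s$ the set $g_s\Omega$ is
admissible for $H$. Let $q_{1,s},\dots,q_{m,s}$ be the branches on it. On
$\Omega$ we have
\[
\prod_{i=1}^m(Z-c_s\,q_{i,s}\circ g_s)
=Z^m+\sum_{j=1}^m(c_s^{\,j}\,a_j\circ g_s)Z^{m-j}.
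\]
The coefficients on the right are uniformly bounded, and therefore so are the
functions $c_s\,q_{i,s}\circ g_s$. By Montel's theorem, along a subsequence they
converge locally uniformly to holomorphic functions $\bar q_i$. Then
$\bar f=\prod_i(Z-\bar q_i)$ on $\Omega$. So $(\bar f,\bar H)$ is a split pair
and (c) holds.
\end{proof}

For symmetric matrices we can identify the limit. Let $B_n$ be the group of
invertible lower triangular $n\times n$ matrices, acting on $\Sym_n$ by
$S\mapsto LSL^T$. It is connected and solvable.

\begin{lemma}\label{lem:monomial}
Let $V=(\Sym_n)^p$ and $G=(B_n)^p$. Suppose that $\prod_{t\le p}\det S_t$
divides a split pair on $V$. Then on a ball around $(I,\dots,I)$ the pair has a
$G$-limit of the form
\[
M(S_1,\dots,S_p)=\prod_{t=1}^p\prod_{j=1}^n\Delta_j(S_t)^{\mu_{t,j}},
\]
where all $\mu_{t,j}\ge0$ and all $\mu_{t,n}>0$.
\end{lemma}
\begin{proof}
By the Cholesky factorization over $\C$, the orbit of $(I,\dots,I)$ is the dense
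open set on which no $\Delta_j(S_t)$ vanishes. A non-zero semi-invariant has no
zero on this orbit, since otherwise it would vanish on all of it. By the
Nullstellensatz it is a constant times a monomial in the irreducible polynomials
$\Delta_j(S_t)$. Two semi-invariants with the same character are proportional,
since their ratio is constant on the orbit.

Now apply Lemma~\ref{lem:degenerate}. Then $\bar H(I,\dots,I)\neq0$, so a small
ball around this point is admissible. By unique factorization, each non-zero
$\bar a_i$ is a constant $\kappa_i$ times a monomial with exponent vector
$i\mu$, where $\mu\ge0$ does not depend on $i$. Since $\det S_t$ divides
$\bar a_i$, we have $\mu_{t,n}>0$. Put $\kappa_i=0$ when $\bar a_i=0$. Then
$\bar f=Z^m+\sum_i\kappa_iM^iZ^{m-i}$ on the ball. The $\kappa_i$ are not all
zero, so $Z^m+\sum_i\kappa_iZ^{m-i}$ has a root $\zeta\ne0$. Thus $\zeta M$ is a
branch of $(\bar f,\bar H)$, and $M$ is a $G$-limit of the original pair.
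\end{proof}

We need the first terms of one factor of $M$. Let $E$ be symmetric with zero
diagonal, and let $E_j$ be its leading $j\times j$ block. Then
$\log\Delta_j(I+E)=-\tr(E_j^2)/2+\tr(E_j^3)/3+O(\|E\|_F^4)$. Put
$\lambda_k=\sum_{j\ge k}\mu_j$, so that $\lambda_k\ge\mu_n>0$. Summing over $j$
and exponentiating gives
\begin{equation}\label{eq:expand}
\prod_{j=1}^n\Delta_j(I+E)^{\mu_j}
=1-\sum_{i<k}\lambda_kE_{ik}^2
+2\sum_{i<j<k}\lambda_kE_{ij}E_{jk}E_{ki}+O(\|E\|_F^4).
\end{equation}

\begin{corollary}\label{cor:core}
If $\prod_{t\le p}\det S_t$ divides a $\rho$-cheap split pair on $(\Sym_n)^p$,
then $\rho\ge p\lfloor n/3\rfloor^\omega$.
\end{corollary}
\begin{proof}
Take $M$ from Lemma~\ref{lem:monomial}. Then $D^3M(I,\dots,I)$ has border rank
at most $\rho$. Let $J_1<J_2<J_3$ be consecutive intervals of
$h=\lfloor n/3\rfloor$ indices. In each factor $\Sym_n$, restrict the three
arguments to symmetric matrices supported on $J_1\times J_2$, $J_2\times J_3$
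and $J_3\times J_1$ respectively, together with the transposed positions. By
\eqref{eq:expand} the restricted form is
\[
2\sum_{t=1}^p\ \sum_{i\in J_1,\,j\in J_2,\,k\in J_3}
\lambda_{t,k}\,X^{(t)}_{ij}Y^{(t)}_{jk}Z^{(t)}_{ki}.
\]
Every $\lambda_{t,k}$ is positive. After rescaling the $Z^{(t)}_{ki}$, this is
the direct sum of $p$ copies of $\langle h,h,h\rangle$. Apply
Theorem~\ref{thm:tau}.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{thm:solve}
Suppose a randomized algorithm of cost $T$ outputs the first coordinate of
$A^{-1}e_1$ with positive probability, for each $A$ in some non-empty open set
of invertible real symmetric $n\times n$ matrices. Then
\[
6T+2\ge\lfloor n/3\rfloor^\omega .
\]
If it does so for $p$ matrices at once, on a non-empty open set of $p$-tuples,
then $6T+2\ge p\lfloor n/3\rfloor^\omega$. In particular, solving a positive
definite $n\times n$ system has cost $\Omega(n^\omega)$, and solving one of
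bandwidth $w\le n$ has cost $\Omega(nw^{\omega-1})$.
\end{theorem}
\begin{proof}
At no extra cost the algorithm can output $y=\sum_{t\le p}(A_t^{-1})_{11}$. The
$t$th summand is a non-zero polynomial of degree $n-1$ divided by the
irreducible polynomial $\det A_t$, and the other summands do not involve $A_t$.
So each $\det A_t$ divides the reduced denominator of $y$. Apply
Lemma~\ref{lem:pair} and Corollary~\ref{cor:core}. For bandwidth $w\ge3$, use
block diagonal systems with $\lfloor n/w\rfloor$ blocks of size $w$, padded with
an identity block. For $w<3$, use diagonal systems: the second derivatives of
the $n$ outputs $1/A_{ii}$ are linearly independent, so $3T\ge n$ by
Lemma~\ref{lem:jets}(a).
\end{proof}

\begin{remark}\label{rem:blackbox}
Theorem~\ref{thm:solve} cannot be proved by a program that multiplies matrices
using the solver as a subroutine. Suppose $Ax=b$ is an $s\times s$ system whose
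entries are values of such a program. In the notation of Lemma~\ref{lem:jets},
\[
x^{(2)}=(A^{(0)})^{-1}\bigl(b^{(2)}-A^{(2)}x^{(0)}-A^{(1)}x^{(1)}\bigr),
\]
and this involves only $s^2$ new products of linear forms. So a program of cost
$T$ that multiplies matrices using solves of sizes $s_1,s_2,\dots$ already
bounds the rank of matrix multiplication by $O(T+\sum_is_i^2)$. Such a reduction
cannot show that a solve costs more than $O(s^2)$.
\end{remark}

The next theorem is the rectangular counterpart of Corollary~\ref{cor:core}.

\begin{theorem}\label{thm:gram}
Let $d\ge2$, $n>2d$ and $h=\lfloor d/2\rfloor$. If $\det(A^TA)$ divides a
$\rho$-cheap split pair on $\C^{n\times d}$, then $\rho\ge\BR(h,n-2d,h)$.
\end{theorem}
\begin{proof}
All non-degenerate quadratic forms on $\C^n$ are equivalent. So after a linear
change of coordinates we may write $A=(P,X,W)$, with $P,W\in\C^{d\times d}$ and
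$X\in\C^{(n-2d)\times d}$, in such a way that $A^TA$ becomes
\[
\Gram(A)=P^TW+W^TP+X^TX .
\]
Let $G$ be the group of block lower unitriangular transformations that preserve
$\Gram$. It consists of the maps
\[
(P,X,W)\mapsto\bigl(P,\ X+BP,\ W-B^TX-\tfrac12B^TBP+CP\bigr),
\]
where $B\in\C^{(n-2d)\times d}$ is arbitrary and $C^T=-C$. This group is
connected and unipotent, so it is solvable and has no non-trivial characters.
Lemma~\ref{lem:degenerate} gives a $\rho$-cheap split pair $(\bar f,\bar H)$
divisible by $\det\Gram$. The polynomial $\bar H$ and a power of each $\bar a_j$
are $G$-invariant. Since $G$ is connected, each $\bar a_j$ is $G$-invariant too.

Fix an invertible $P_0$ such that neither $\bar H$ nor the tuple $(\bar a_j)_j$
vanishes identically on the slice $\{P=P_0\}$. For $S\in\Sym_d$ put
$\iota(S)=(P_0,0,\frac12P_0^{-T}S)$, so that $\Gram(\iota(S))=S$. Every $A$ in
the slice lies in the orbit of $\iota(\Gram(A))$: the choice $B=-XP_0^{-1}$
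clears $X$, and then a choice of $C$ clears the skew-symmetric part of
$P_0^TW$. Let $f'=\bar f\circ\iota$ and $H'=\bar H\circ\iota$. Then
\begin{equation}\label{eq:slice}
\bar f=f'\circ\Gram\quad\text{and}\quad\bar H=H'\circ\Gram
\qquad\text{on the slice.}
\end{equation}
In particular $H'\neq0$ and $f'\ne Z^m$. If $\Omega$ is admissible for $H'$,
then a small convex neighborhood of $\iota(\Omega)$ is admissible for $\bar H$.
So $(f',H')$ is a split pair on $\Sym_d$, divisible by $\det S$. Each of its
branches has the form $\varphi=q\circ\iota$ for a branch $q$ of
$(\bar f,\bar H)$.

Fix such a branch and a point $S$ in its domain. By \eqref{eq:slice}, near
$\iota(S)$ the restriction of $q$ to the slice equals $\varphi'\circ\Gram$ for
some branch $\varphi'$ of $(f',H')$. Composing with $\iota$ shows that
$\varphi'=\varphi$. Thus, for $X,Y\in\C^{(n-2d)\times d}$ and $E\in\Sym_d$,
\[
q\bigl(P_0,\ \alpha X+\beta Y,\ \tfrac12P_0^{-T}(S+\gamma E)\bigr)
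=\varphi\bigl(S+\gamma E+(\alpha X+\beta Y)^T(\alpha X+\beta Y)\bigr).
\]
Comparing coefficients of $\alpha\beta\gamma$, we find that
\begin{equation}\label{eq:hessian}
(X,Y,E)\ \mapsto\ D^2\varphi(S)[X^TY+Y^TX,\ E]
\quad\text{has border rank at most }\rho .
\end{equation}

Property \eqref{eq:hessian} passes from $\varphi$ to
$S\mapsto c\,\varphi(LSL^T)$, by substituting $XL^T$, $YL^T$ and $LEL^T$ for the
three arguments. It also passes to locally uniform limits. So it holds at $S=I$
for the function $M$ that Lemma~\ref{lem:monomial} produces from $(f',H')$.
Restrict $X$ to the first $h$ columns, $Y$ to the next $h$ columns, and $E$ to
the corresponding two off-diagonal blocks. By \eqref{eq:expand} the form becomes
\[
-2\sum_{i\le h<k\le2h}\lambda_k\,(X^TY)_{ik}\,E_{ik}.
\]
After rescaling the $E_{ik}$, this is $\langle h,n-2d,h\rangle$.
\end{proof}

The last theorem of this section says that a cheap rational algorithm cannot
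notice that a matrix is singular. We include one extra scalar input $\eps$,
which we need for leverage scores.

\begin{theorem}\label{thm:blind}
Consider a deterministic rational algorithm whose inputs are a real symmetric
$n\times n$ matrix $A$ and a real number $\eps$, and whose cost $T$ satisfies
$6T+8<\lfloor n/3\rfloor^\omega$. For almost every $U\in\R^{n\times(n-1)}$ there
is an $\eta>0$ with the following properties. All inputs with
$\|A-UU^T\|_F<\eta$ and $0<\eps<\eta$ follow the same path. On any two such
inputs with the same $\eps$, the two values of each output are both zero or have
ratio in $[1/2,2]$.
\end{theorem}
\begin{proof}
Consider a path that some input follows. Its values are rational functions of
$(A,\eps)$. Let $v$ be one that is not identically zero. By
Lemma~\ref{lem:denominator} we can write $v=P/Q$, where $Q$ and $P=Qv$ are
non-zero polynomials and $Q$ is a product of powers of divisors. Append the step
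$1/v$ to the path. Then $PQ=Q^2v$ is a product of powers of divisors in a
program of cost at most $T+1$. By Lemma~\ref{lem:jets}(b), $D^3(PQ)$ has border
rank at most $6T+8$ on a dense set of complex points, and hence everywhere.

Let $\bar P(A)$ and $\bar Q(A)$ be the lowest non-zero coefficients of $P$ and
$Q$ as polynomials in $\eps$. Then $\bar P\bar Q$ is the limit as $\eps\to0$ of
scalar multiples of $(PQ)(\cdot,\eps)$. So $(Z-\bar P\bar Q,\,1)$ is a
$(6T+8)$-cheap split pair on $\Sym_n$. By Corollary~\ref{cor:core}, $\det A$
does not divide $\bar P\bar Q$. Every singular complex symmetric matrix is
$UU^T$ for some complex $n\times(n-1)$ matrix $U$. Hence $(\bar P\bar Q)(UU^T)$
is a non-zero polynomial in $U$, and it is non-zero for almost every real $U$.

For such a $U$ we have $v=\eps^ew(A,\eps)$, where $e$ is an integer and $w$ is
continuous and non-zero at $(UU^T,0)$. There are finitely many paths and values,
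so almost every $U$ works for all of them. Choose $\eta$ so that each $w$ stays
within a factor $\sqrt2$ of $w(UU^T,0)$ on the region in the statement. Then
every tested value has constant sign on the region, and both claims follow.
\end{proof}

\begin{corollary}\label{cor:tests}
Fix $K\ge1$ and $0\le\theta<1$. A randomized rational algorithm for any of the
following problems, correct with probability at least $2/3$ on each input, has
cost $T$ with $6T+8\ge\lfloor n/3\rfloor^\omega$.
\begin{enumerate}
\item[(a)] Decide whether a symmetric $n\times n$ matrix is singular.
\item[(b)] Decide whether an invertible symmetric matrix is positive definite.
\item[(c)] Estimate the least eigenvalue of a positive definite matrix to within
a factor $K$.
\item[(d)] Given a positive definite $A$ and a vector $b$, find $x$ with
$\|Ax-b\|\le\theta\|b\|$.
\end{enumerate}
\end{corollary}
\begin{proof}
Suppose the cost is smaller. Draw $U$ uniformly from a ball of matrices of rank
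$n-1$ for which a unit vector $w$ in the kernel of $U^T$ has $|w_1|>\theta$. Let
$A_\delta=UU^T+\delta I$, whose least eigenvalue is $\delta$. We apply
Theorem~\ref{thm:blind}, with the input $\eps$ unused.

Fix a tree, and a $U$ for which the theorem holds. For all small enough
$\delta>0$, the tree errs on one of $A_0,A_\delta$ in case (a), on one of
$A_{-\delta},A_\delta$ in case (b), and on one of $A_{\delta^2},A_\delta$ in
case (c). In case (d), take $b=e_1$. The output $x$ on $A_\delta$ stays bounded
as $\delta\to0$. Hence
$\|A_\delta x-b\|\ge|\delta w^Tx-w_1|>\theta$ for small $\delta$, and the tree
errs on $A_\delta$.

By Fatou's lemma, as $\delta\to0$ along a sequence, the expected number of
errors on these one or two inputs has lower limit at least $1$. The expectation
is over the tree and $U$. But it is at most $2/3$ for every small $\delta$, a
contradiction.
\end{proof}

\section{Applications}\label{sec:apps}

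We now turn to the three problems treated in \cite{NN13}. Throughout, $K\ge1$ is
arbitrary and algorithms succeed with probability at least $2/3$ on each input.

\subsection{Approximate Leverage Scores}

The algorithm of \cite{NN13} approximates all leverage scores to within a
constant factor in time $\tilde O(\nnz(A)+r^\omega)$. A single score of a matrix
with full column rank already accounts for the second term.

\begin{theorem}\label{thm:leverage}
Suppose a randomized rational algorithm of cost $T$ approximates, to within a
factor $K$, the last leverage score of every $(r+1)\times r$ matrix of rank $r$.
Then $6T+8\ge\lfloor r/3\rfloor^\omega$.
\end{theorem}
\begin{proof}
Suppose not. Run the algorithm on the matrix obtained by appending the row
$\eps e_1^T$ to a symmetric $r\times r$ matrix $A$. Take $U$, $w$ and $A_\delta$
as in the proof of Corollary~\ref{cor:tests}, and let $\eps=\delta^2$.

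If $A=A_0$, the matrix has rank $r$ and maps $w$ to $\eps w_1e_{r+1}\neq0$. So
its last leverage score is $1$. If $A=A_\delta$, the last leverage score is
\[
\eps^2e_1^T(A_\delta^2+\eps^2e_1e_1^T)^{-1}e_1\le\eps^2/\delta^2=\delta^2 .
\]
By Theorem~\ref{thm:blind}, for each tree, almost every $U$ and all small enough
$\delta$, the two outputs are both zero or within a factor $2$ of each other.
One of them is wrong as soon as $2K^2\delta^2<1$. Fatou's lemma gives a
contradiction as before.
\end{proof}

\subsection{Least Squares Regression}

In the next theorem, running time counts the entries read as well as the
arithmetic operations.

\begin{theorem}\label{thm:approx}
Let $N\ge r^2$. Every randomized algorithm for $K$-approximate regression needs
time $\Omega(N+r^\omega)$ in the worst case over matrices of rank $r$ with
$O(N)$ non-zero entries.
\end{theorem}
\begin{proof}
If $A$ is an invertible $r\times r$ matrix, then the optimal residual is zero.
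So the only $K$-approximate solution is $A^{-1}b$, and Theorem~\ref{thm:solve}
gives the bound $\Omega(r^\omega)$.

The bound $\Omega(N)$ is folklore. Let $A$ consist of $I_r$ followed by $N$ rows
equal to $\eta e_1^T$, where $\eta=1/(2K\sqrt N)$, and let $b=e_1$. The optimal
residual is at most $1/(2K)$, so a valid output has $x_1\ge1/2$. Now change one
of the $N$ rows, chosen at random, to $4Ke_1^T$. The optimal residual is at most
$1$, so a valid output has $x_1\le1/4$. Telling the two cases apart requires
reading $\Omega(N)$ entries.
\end{proof}

For exact regression the number of rows enters the matrix multiplication term.

\begin{theorem}\label{thm:exact}
Let $d\ge2$, $n>2d$ and $h=\lfloor d/2\rfloor$. A randomized algorithm for exact
$n\times d$ regression has cost $T$ with $6T+2\ge\BR(h,n-2d,h)$. Consequently
exact regression has cost $\Omega(\BR(d,n,d))$ for all $n\ge d$.
\end{theorem}
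\begin{proof}
Fix $b=e_1$. When $A$ has rank $d$, the first coordinate of the solution is
\[
y=\frac{e_1^T\adj(A^TA)A^Te_1}{\det(A^TA)} .
\]
We claim that the denominator is irreducible over $\C$. The group $SO_n(\C)$ is
connected and has no non-trivial characters, so each irreducible factor is
invariant under $A\mapsto gA$ for $g\in SO_n(\C)$. Since $d<n$, the first
fundamental theorem of invariant theory \cite{Weyl46} says that every such
invariant is a polynomial in the entries of $A^TA$. The map $A\mapsto A^TA$ is
onto $\Sym_d$, and the determinant is irreducible there. This proves the claim.

At the matrix with columns $e_1+\sqrt{-1}\,e_2,\ e_3,\dots,e_{d+1}$, the
denominator of $y$ is $0$ and the numerator is $1$. So the fraction is reduced.
Lemma~\ref{lem:pair} and Theorem~\ref{thm:gram} now give the first statement.
This implies the second statement when $n\ge3d$. When $d\le n<3d$, pad a square
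system with zero rows. The proofs of Corollary~\ref{cor:core} and
Theorem~\ref{thm:solve} show that $6T+2\ge\BR(h',h',h')$ for
$h'=\lfloor d/3\rfloor$, and this is $\Omega(\BR(d,n,d))$.
\end{proof}

\subsection{Low Rank Approximation}

The term $nk^{\omega-1}$ in \cite{NN13} comes from multiplying matrices with
about $k$ columns and $n$ rows by matrices of size about $k\times k$. We show
that such a product is unavoidable, even when the input is no larger than the
output.

\begin{theorem}\label{thm:lowrank}
Let $n>2k$. Suppose a randomized algorithm of cost $T$ computes a
$K$-approximate rank-$k$ factorization of every $n\times n$ matrix whose
non-zero entries lie in the union of its first $k$ rows and first $k$ columns.
Then $6T\ge\BR(n-2k,k,k)$. In particular, $T=\Omega(\BR(n,k,k))$ when $n\ge3k$.
\end{theorem}
\begin{proof}
Let $z=(M,X,Y)$ range over a small cube centered at $(I,0,0)$, where $M$ is
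$k\times k$ and $X,Y^T$ are $(n-k)\times k$. The cube is small enough that
$M^{-1}$ is bounded on it. Write the input and the output as
\[
A=\begin{pmatrix}M&\eps Y\\ \eps X&0\end{pmatrix},\qquad
L=\begin{pmatrix}L_1\\ L_2\end{pmatrix},\qquad
R=\begin{pmatrix}R_1&R_2\end{pmatrix},
\]
with $L_1,R_1$ of size $k\times k$. In this proof, asymptotic notation refers to
$\eps\to0^+$ with everything else fixed. Replacing the zero block of $A$ by
$\eps^2XM^{-1}Y$ gives a matrix of rank $k$. So a valid output has
$\|A-LR\|_F=O(\eps^2)$, and therefore
\begin{equation}\label{eq:close}
\Psi(z):=(\tilde M,\tilde X,\tilde Y)
:=(L_1R_1,\ L_2R_1/\eps,\ L_1R_2/\eps)=z+O(\eps).
\end{equation}

\medskip\noindent\emph{Choosing a point.}
By the reverse Fatou lemma, some tree succeeds on at least half of the cube for
a sequence of values $\eps\to0$. Along a subsequence, one fixed path of this
tree is followed and succeeds on a set $\mathcal U_\eps$ whose measure is
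bounded below. The sets $\mathcal U_\eps$ and the values on the path form
semialgebraic families in $\eps$.

Let $g$ be a coordinate of $\Psi(z)-z$, so that $|g|=O(\eps)$ on
$\mathcal U_\eps$. By Fact~\ref{fact:semi}(b), the restriction of $g$ to a line
parallel to an axis has $O(1)$ monotone pieces. Hence
$\int_{\mathcal U_\eps}|\partial_ig|=O(\eps)$ for each $i$. By Markov's
inequality, all the first partial derivatives are at most $\eps^{1/2}$ in
magnitude outside a set of measure $O(\eps^{1/2})$. The remaining sets, and the
partial derivatives on them, again form semialgebraic families. Repeating the
argument shows that all the second partial derivatives are at most $\eps^{1/4}$
in magnitude outside a further set of measure $O(\eps^{1/4})$.

The hypotheses of Lemma~\ref{lem:jets} hold at almost every point of
$\mathcal U_\eps$. So for each small $\eps$ in the subsequence we can fix a
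point at which they hold and
\[
\Psi=z+o(1),\qquad J:=D\Psi=\mathrm{Id}+o(1),\qquad D^2\Psi=o(1).
\]
At this point $\tilde M$ is invertible, and so are $L_1$ and $R_1$. From now on
everything is evaluated at this point, and $\partial_u$ denotes the derivative
in direction $u$.

\medskip\noindent\emph{Splitting a matrix into two parts.}
For $B\in\R^{k\times k}$ let $u=J^{-1}(B,0,0)$, so that $\partial_u\tilde M=B$,
$\partial_u\tilde X=0$ and $\partial_u\tilde Y=0$. Define the linear maps
$a(B)=R_1^{-1}\,\partial_uR_1$ and $b(B)=(\partial_uL_1)L_1^{-1}$.
Differentiating $\tilde M=L_1R_1$ gives
\begin{equation}\label{eq:split}
B=b(B)\tilde M+\tilde Ma(B).
\end{equation}

\medskip\noindent\emph{The left factor multiplies by the first part.}
Let $\Gamma$ be an $(n-2k)\times(n-k)$ matrix with orthonormal rows such that
$\Gamma L_2=0$. For $C\in\R^{(n-2k)\times k}$ let $v=J^{-1}(0,\Gamma^TC,0)$.
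Differentiate $\eps\tilde X=L_2R_1$ once and multiply on the left by $\Gamma$.
This gives $\Gamma\partial_uL_2=0$ and $\Gamma\partial_vL_2=\eps CR_1^{-1}$.
Differentiating twice and multiplying by $\Gamma$ then gives
\[
\eps\,\Gamma\,\partial_u\partial_v\tilde X
=\Gamma(\partial_u\partial_vL_2)R_1+\eps\,Ca(B).
\]
As a bilinear map of $(B,C)$, the expression
$\Gamma\partial_u\partial_v\tilde X$ is $o(1)$. By Lemma~\ref{lem:jets}(a),
$\partial_u\partial_vL_2=\sum_{t\le3T}\ell_t(u)\ell_t(v)W_t$ for some matrices
$W_t$ that do not depend on $u$ and $v$. Let $E$ range over
$\R^{k\times(n-2k)}$. It follows that the trilinear form $\tr(C\,a(B)\,E)$ is
within $o(1)$ of a form of rank at most $3T$.

\medskip\noindent\emph{The right factor multiplies by the second part.}
Let $\Gamma'$ be an $(n-2k)\times(n-k)$ matrix with orthonormal rows such that
$R_2\Gamma'^T=0$, and let $v=J^{-1}(0,0,E\Gamma')$. The same computation for
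$\eps\tilde Y=L_1R_2$ gives
\[
\eps\,(\partial_u\partial_v\tilde Y)\Gamma'^T
=L_1(\partial_u\partial_vR_2)\Gamma'^T+\eps\,b(B)E .
\]
So $\tr(C\,b(B)\,E)$ is also within $o(1)$ of a form of rank at most $3T$.

\medskip\noindent\emph{Conclusion.}
By \eqref{eq:split},
\[
\tr(CBE)=\tr\bigl(C\,b(B)\,(\tilde ME)\bigr)+\tr\bigl((C\tilde M)\,a(B)\,E\bigr).
\]
Since $\tilde M$ is bounded, the right side is within $o(1)$ of a form of rank
at most $6T$. The left side is $\langle n-2k,k,k\rangle$ and does not depend on
$\eps$. So its border rank is at most $6T$.
\end{proof}

\end{document}
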